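\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title{Colouring sparse random graphs is hard for cutting planes}
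\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for each constant $d\geq 6$, with high probability every cutting planes refutation of the $3$-colourability of a random $d$-regular graph, or of $G(n,d/n)$, has $n^{\Omega(\log n)}$ lines. The bound holds for dag-like semantic proofs with arbitrary coefficients. The argument uses neither interpolation nor communication complexity. It combines a local, unbiased rounding procedure for fractional colourings of sparse graphs with a geometric descent through the lines of the refutation. As a corollary, superpolynomially many split cuts are needed to make the linear relaxation of the problem infeasible.
\end{abstract}

\section{Introduction}

How hard is it to certify that a sparse random graph cannot be coloured? Given an $n$-vertex graph $G$ and $k\geq3$, let $\Col_k(G)$ be the system
\[
0\leq x_{v,c}\leq1,\qquad \sum_{c\in[k]}x_{v,c}=1,\qquad x_{u,c}+x_{v,c}\leq 1\quad\text{for each edge }uv.
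\]
If $G$ is a random $d$-regular graph or is drawn from $G(n,d/n)$, with $d\geq6$, then $\Col_3(G)$ has no integer solution with high probability. Beame--Culberson--Mitchell--Moore~\cite{BCMM} proved that resolution needs exponential size to establish this. Extending their bound to stronger proof systems has been a long-standing goal; see~\cite{LN} and~\cite[\S1.1]{CRNPR}. It was reached for polynomial calculus by Conneryd--de Rezende--Nordstr\"om--Pang--Risse~\cite{CRNPR}, and a recent theorem of Pang~\cite{Pang} transfers their result to resolution over parities. In the other direction, degree-two sum-of-squares refutes the $k$-colourability of random $d$-regular graphs once $d\geq4k^2$~\cite{BKM}.

The list leaves out \emph{cutting planes}~\cite{CCT}, the proof system that models the cuts of integer programming. To our knowledge, no superpolynomial lower bound was known for it on these instances. The standard methods divide the variables between two players and then apply monotone interpolation or dag-like communication complexity. Here, such a division loses all the difficulty. For large $d$, the independence number of $G$ is below $n/6$, so a player who holds half of the vertices already holds a subgraph that is not $3$-colourable.

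\paragraph{Contributions}
We work directly with the geometry of the refutation. The property of colouring that we exploit is visible on a single edge $uv$. Suppose that the colour of $u$ is uniform on $\{2,3\}$. Give $v$ colour $1$ with probability $\frac13$, and otherwise give it the only remaining legal colour. Then $v$ is exactly uniform on $\{1,2,3\}$: the bias of $u$ has been forgotten. In a sparse graph, this lets us colour any small set of vertices through local steps that preserve all expectations. The resulting noise is so weak that it barely moves any of the halfspaces in a short refutation, and we turn this fact into a lower bound.

\begin{thm}\label{thm:main}
Fix integers $d\geq6$ and $k\geq3$, and let $G$ be a random $d$-regular graph on $n$ vertices or be drawn from $G(n,d/n)$. With high probability, every semantic cutting planes refutation of $\Col_k(G)$ has $n^{\Omega(\log n)}$ lines.
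\end{thm}

No restriction is placed on the coefficients, the depth, or the shape of the refutation. Since the chromatic number grows with $d$, refuting $3$-colourability remains hard for graphs of arbitrarily large constant chromatic number. The result also covers the usual general-purpose cuts, such as Gomory--Chv\'atal, mixed-integer rounding, and lift-and-project cuts.

\begin{cor}\label{cor:split}
For $G$ as in Theorem~\ref{thm:main}, with high probability, $n^{\Omega(\log n)}$ split cuts must be added to $\Col_3(G)$ before it becomes infeasible over the reals.
\end{cor}

\paragraph{Related work}
Exponential lower bounds for cutting planes go back to Pudl\'ak~\cite{Pudlak}; see~\cite{FHL} for the semantic system and~\cite{GGKS} for lifting. On random inputs, they are known for CNFs of logarithmic width~\cite{FPPR,HP,Sokolov} and for the binary encoding of clique in dense graphs~\cite{REGJR}. Geometric arguments have given lower bounds on rank and depth~\cite{BGHMP,FGI,DGGM}.

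Local consistency of colouring on sparse graphs was studied in~\cite{BCMM} and by Atserias--Dalmau~\cite{AD}. Ciardo--\v{Z}ivn\'y~\cite{CZ} showed that sparse hypergraphs of large girth contain many pendent edges or long \emph{fibers} (chains whose inner joints have degree two), and that partial homomorphisms to aperiodic templates extend over both. Lemma~\ref{lem:fibers} is a relative version of their structural result for graphs, and Section~\ref{sec:forget} gives an expectation-preserving version of the extension step. We also use closure in the style of~\cite{AR}, martingale rounding as in discrepancy theory~\cite{LM}, the head--tail decomposition of a linear form~\cite{MS}, and the Fourier-analytic existence method of Kuperberg--Lovett--Peled~\cite{KLP}. We prove all of these in the form needed.

\paragraph{Notation}
A point $\by\in\R^{3n}$ has a block $y_v\in\R^3$ for each vertex $v$. Norms are Euclidean unless marked otherwise, $P_V$ is the orthogonal projection onto $V$, and logarithms are natural. For a vertex set $Y$, we write $e(Y)$ for the number of edges of $G[Y]$, and $\overline Y$ for $Y$ together with its neighbours. Throughout,
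\[
\beta=10^{-4},\qquad N=n^{1/50},\qquad D=N^{1.1},\qquad \Lambda=N^6,\qquad \eta=N^{-19}.
\]

\section{Overview of the proof}

We keep a fractional colouring, the \emph{centre}, inside an affine subspace of $\R^{3n}$. For each line of the refutation, we measure the distance from the centre to the locally consistent points of the subspace that violate the line. Axioms are infinitely far, while the last line is at distance zero. The aim is to show that some line remains near even after all lines have been ruled out.

\subsection{Sparsity}
Call a vertex \emph{bad} if it has degree more than $\Delta$ or lies on a cycle of length at most $100$. For $0<\delta<1$, we say that $G$ is \emph{$(\Delta,\delta)$-sparse} if it has at most $\beta\delta n/10$ bad vertices and
\begin{equation}\label{eq:sparse}
e(Y)\leq(1+\beta)|Y|\qquad\text{whenever }|Y|\leq\delta n.
\end{equation}
Let $\PP$ be the polytope of the points $\by\in\R^{3n}$ whose restriction to each set $U$ of at most $\sqrt n$ vertices is a convex combination of proper $3$-colourings of $G[U]$. Randomness enters only through the first of the next two results.

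\begin{prop}\label{prop:random}
For each $d$ there are $\Delta,\delta$ such that both random graphs of Theorem~\ref{thm:main} are $(\Delta,\delta)$-sparse with high probability.
\end{prop}

\begin{thm}\label{thm:sparse}
Let $G$ be $(\Delta,\delta)$-sparse, with $n$ large. Every semantic cutting planes refutation whose axioms are valid on $\PP$ has $n^{\Omega(\log n)}$ lines.
\end{thm}

From now on, implied constants depend only on $\Delta$, and $n$ is large in terms of $\Delta$ and $\delta$.

\subsection{Forgetting and anchors}
Sparsity allows us to colour any requested vertices by a martingale with bounded, local increments (Section~\ref{sec:forget}). We shall also need to keep about $N$ integer linear forms, the \emph{anchors}, exactly constant. Anchors can hide arithmetic constraints, such as a parity condition on a few vertices. A determinant argument removes these by colouring a sublinear number of further vertices (Section~\ref{sec:anchors}). A centre together with its anchors is called a \emph{state}.

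\subsection{Margins and sampling}
If a line is violated at distance $r$, then by moving $O(r)$ we can violate it with a margin $r$ (Section~\ref{sec:margins}). We can then pass to a new state, adding one anchor if we wish, while bringing no line closer by more than $N$ (Section~\ref{sec:sampling}). Together, these facts imply that a line violated with a large margin has a premise violated nearby. This is the only place where soundness over the Boolean points is used.

\subsection{Descent}
Take the \emph{first} line that is violated within distance $r$, and move to a point $\bz$ that violates it with a margin. If few earlier lines are violated near $\bz$, we continue from $\bz$ with a radius smaller by a constant factor and with $N$ times fewer lines. Otherwise, we stay where we are and anchor the direction of $\bz$. By convexity, this pushes all those lines away, so it can happen only $O(N)$ times. There is room for $\Omega(\log n)$ reductions of the radius, which gives the bound $N^{\Omega(\log n)}$ (Section~\ref{sec:final}).

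\subsection{Epilogue}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Setting $x_{v,c}=0$ for $c>3$ turns a refutation of $\Col_k(G)$ into one whose axioms are valid on $\PP$. Apply Proposition~\ref{prop:random} and Theorem~\ref{thm:sparse}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
A split cut is valid on both sides of an integer disjunction. By the theorems of Farkas and Carath\'eodory, on each side it follows from a single nonnegative combination of $O(n)$ earlier inequalities. These two combinations are derivable in $O(n)$ lines, and together they imply the cut on Boolean points. Real infeasibility is likewise certified in $O(n)$ lines.
\end{proof}

Our bound is superpolynomial but not exponential, because the radius shrinks geometrically during the descent. We do not know whether the true complexity is exponential, nor whether the bound extends to branch-and-cut with general disjunctions.

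\section{The cutting planes proof system}
A \emph{semantic cutting planes refutation} is a sequence of inequalities $\ell(\bx)\geq b$ with real coefficients, called \emph{lines}, that ends with $0\geq1$. Each line is an axiom, or holds at every Boolean point that satisfies two earlier lines, its \emph{premises}. This includes the usual rules of linear combination and rounding.

For a line $h$ of the form $\ell\geq b$, fix $b'<b$ such that $\ell$ takes no value in $(b',b)$ on Boolean points, and put
\[
H_h^-=\{\ell\leq b'\},\qquad H_h^+=\{\ell\geq b\}.
\]
We allow $\emptyset$ and $\R^{3n}$ as halfspaces. If $h$ is an axiom valid on $\PP$, then $H_h^-\cap\PP=\emptyset$. If $h$ is the last line, then $H_h^-=\R^{3n}$. If $h$ has premises $g,g'$, then $H_h^+,H_g^-,H_{g'}^-$ cover the Boolean points. An \emph{assignment} is a Boolean point that gives each vertex exactly one colour; it need not be proper.

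\section{Sparsity}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
In $G(n,d/n)$ and in the configuration model, any $m\leq n/4$ given pairs are all edges with probability at most $(2d/n)^m$. Take $m=\lfloor(1+\beta)s\rfloor+1$. For small $\delta$, the expected number of sets of size $s\leq\delta n$ violating~\eqref{eq:sparse} is at most
\[
(en/s)^s(eds/n)^m\leq\big(e(ed)^{1+\beta}(s/n)^\beta\big)^s,
\]
and the sum of these terms is $o(1)$. The expected number of vertices on short cycles is bounded. The configuration model is simple with probability bounded away from zero, so in the regular case we can take $\Delta=d$. In $G(n,d/n)$, the proportion of vertices of degree above $\Delta$ converges in probability to a Poisson tail, which is below $\beta\delta/20$ for large $\Delta$.
\end{proof}

For $2\leq i\leq8$, let $\omega_i(Y)=(1+i\beta)|Y|-e(Y)$. A set $X$ is \emph{$i$-closed} if it contains the bad vertices and $\omega_i(Y)\geq\omega_i(X)$ for all $Y\supseteq X$ with $|Y|\leq\delta n$. Such a set is also $j$-closed for $j\geq i$. If $U$ contains the bad vertices, let $\cl_i(U)$ be a fixed minimiser of $\omega_i$ among the supersets of $U$ of size at most $\delta n$. It is $i$-closed, and
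\begin{equation}\label{eq:weight}
\omega_i(\cl_i(X\cup U))\leq\omega_i(X)+2|U|.
\end{equation}
If $X$ is $i$-closed and $X'=\cl_{i+1}(X\cup U)$, then $\omega_{i+1}(X')\geq\omega_{i+1}(X)+\beta|X'\setminus X|$. Hence,
\begin{equation}\label{eq:closure}
|X'\setminus X|\leq 2|U|/\beta.
\end{equation}
Every closed set that we use will satisfy $\omega_2(X)\leq\beta\delta n/5+o(n)$; see Definitions~\ref{def:state} and~\ref{def:pert}. By~\eqref{eq:sparse}, it then has size at most $\delta n/4$, so there is always room to add $o(n)$ vertices.

An \emph{ear of $X$ of size $j$} is a path on $j\geq1$ vertices outside $X$, together with two distinct edges joining its first and last vertex to $X$. We call $X$ \emph{tame} if it contains the bad vertices and has no ear of size less than $20$. An $8$-closed set is tame, as an ear of size $j$ gives $j+1\leq(1+8\beta)j$.

\begin{lem}\label{lem:fibers}
Let $X$ be $8$-closed and let $Y\supseteq X$ be tame, with $|Y|\leq\delta n$. There is a chain of tame sets from $X$ to $Y$ in which each increment is a single vertex or a path on $20$ vertices.
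\end{lem}
\begin{proof}
Assume that $Y'=Y\setminus X$ is nonempty, and take degrees in $G[Y]$. If a vertex of $Y'$ has degree at most one, let $A$ consist of it. Otherwise, writing $e(Y',X)$ for the number of edges between $Y'$ and $X$,
\[
\sum_{v\in Y'}(\deg v-2)+e(Y',X)=2\big(e(Y)-e(X)-|Y'|\big)\leq16\beta|Y'|.
\]
So at least $(1-16\beta)|Y'|$ vertices of $Y'$ have degree two, and at most $48\beta|Y'|$ edges join them to the rest of $Y$. They induce at most $24\beta|Y'|$ paths, and possibly some cycles of length more than $100$. Thus, they contain a path $A$ on $20$ vertices.

An ear of $Y\setminus A$ that leaves $Y$ contains an ear of $Y$. An ear that stays inside $Y$ is impossible in the first case, and contains all of $A$ in the second. So $Y\setminus A$ is tame, and we conclude by induction.
\end{proof}

\section{Forgetting}\label{sec:forget}

A \emph{frame} is a pair $X\subseteq Z$ such that $X$ is tame and each vertex of $Z$ is joined to $X$ by a path of length at most $3$ inside $Z$. We call $X$ the \emph{core}, and the vertices of $Z$ \emph{settled}. An unsettled vertex is a \emph{rim} vertex if it has a settled neighbour, and is \emph{deep} otherwise.

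The set $Z$ has no ear of size at most $3$. Indeed, prolonging both of its ends to $X$ would give an ear of $X$ of size at most $9$, or a cycle of length at most $10$ through an unsettled vertex. Therefore:
\begin{quote}
Each rim vertex has exactly one settled neighbour, its \emph{parent}. No two rim vertices are adjacent. Each deep vertex has at most one rim neighbour.
\end{quote}
In this section, closeness of probability vectors is measured in the maximum norm.

\begin{lem}\label{lem:coupling}
There are absolute constants $\kappa\geq1$ and $0<\alpha_0\leq1/(12\kappa)$ with the following property. Let $\alpha\leq\alpha_0$, and let $q$ be a distribution on $[3]$ within $\alpha$ of uniform. Let $p$ be either within $\alpha$ of uniform, or supported on two colours and within $\kappa\alpha$ of uniform on them. Then $p$ and $q$ have a coupling that avoids equal colours and gives probability at least $1/7$ to every other pair in their supports. In the first case, the law of the second colour given the first is within $\kappa\alpha$ of uniform on the two remaining colours.
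\end{lem}
\begin{proof}
Suppose that $\alpha=0$. In the first case, give each permitted pair weight $1/6$. In the second, with support $\{1,2\}$, give weight $1/3$ to $(1,2),(2,1)$ and weight $1/6$ to $(1,3),(2,3)$. In both cases, the permitted pairs form a connected bipartite graph. A change in the marginals can thus be absorbed along a fixed spanning tree, by changes of the same order in the weights. Choose $\kappa$ from the first case, and then choose $\alpha_0$ small.
\end{proof}

\begin{defn}
A \emph{position} of \emph{bias} $\alpha\leq\alpha_0$ is a frame together with a point $\by$ whose blocks are probability vectors. The support $L(v)$ of $y_v$ is the \emph{list} of $v$. We require the following.
\begin{itemize}
\item Adjacent settled vertices have disjoint lists. A settled vertex with more than one colour in its list is \emph{loose}. All its neighbours are settled, and its nonzero entries are at least a constant $c_0=c_0(\Delta)>0$.
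\item A rim vertex has the two colours not used by its parent, and is within $\kappa\alpha$ of uniform on them.
\item A deep vertex is within $\alpha$ of uniform on $[3]$.
\end{itemize}
The position is \emph{firm} if it has no loose vertex.
\end{defn}

For a vertex set $A$, let $A^+$ consist of $A\setminus Z$ and the unsettled neighbours of the rim vertices in $A$. Suppose that $T=A^+$ and that $Z\cup T$ is the settled set of a new frame. Each new rim vertex $w$, and its parent $u\in T$, were then deep in the old frame. To \emph{settle $T$} in a point $\by$, draw a proper colouring of $G[T]$ with mean $\by|_T$. Then replace each such $y_w$ by its conditional law given the colour of $u$, in the coupling of $y_u$ and $y_w$ from Lemma~\ref{lem:coupling}. This leaves the expectation of $\by$ unchanged.

\paragraph{Steps and requests}
Let $\by$ be a position, and let $X\cup A$ be the successor of its core in a chain from Lemma~\ref{lem:fibers}. Put $T_0=A^+$ and $T_1=(\overline{T_0})^+$. Both $(X\cup A,Z\cup T_0)$ and $(X\cup A,Z\cup T_1)$ are frames. The graph $G[A\cup T_1]$ is connected, has diameter at most $25$, and has no bad vertex. Hence, it is a tree of size $O(1)$.

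A \emph{step} chooses $T\in\{T_0,T_1\}$ uniformly and settles it. The colouring of the forest $G[T]$ is drawn as a Markov chain along each tree, using Lemma~\ref{lem:coupling} on the edges. It has the right marginals, and each proper colouring from the lists has probability at least a constant, which we take as $c_0$. If $T=T_1$ and $T_0\neq\emptyset$, the step also picks a uniform $v\in T_0$ and \emph{hides} its colour: it sets $y_v$ to the conditional law of that colour given the other colours in $T_1$. The result is a position of the same bias, with expectation $\by$.

To \emph{request} a set $U$ in a position with an $8$-closed core $X$, perform the steps along a chain from $X$ to $\cl_2(X\cup U)$. A \emph{run} is a sequence of adaptively chosen requests of total size $o(n)$.

Hiding preserves some freedom on the settled vertices. To measure it, for $\theta\in\R^{3n}$ put
\[
m_v(\theta)=\max_{i,j\in L(v)}\dist(\theta_{v,i}-\theta_{v,j},\Z)^2,\qquad m_\by(\theta)=\sum_v m_v(\theta).
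\]

\begin{prop}\label{prop:run}
Let $\bz$ be a position with an $8$-closed core, and let $\bz^1$ be the outcome of a run from $\bz$. There is a constant $c_1>0$ such that:
\begin{enumerate}
\item[$(i)$] $\E\exp(s\langle\be,\bz^1-\bz\rangle)\leq\exp(O(s^2))$ for each unit vector $\be$ and each $s\in\R$;
\item[$(ii)$] $\Pr[m_{\bz^1}(\theta)<c_1m_\bz(\theta)]\leq\exp(-\Omega(m_\bz(\theta)))$ for each $\theta$;
\item[$(iii)$] $\bz\in\PP$.
\end{enumerate}
\end{prop}
\begin{proof}
A step changes only the blocks in $R=\overline{T_1}\setminus Z$, a set of size $O(1)$ that is known before the step. These vertices are within distance $4$ of $A$ through vertices that are not bad, and the sets $A$ of a run are disjoint. So each vertex lies in $R$ for $O(1)$ steps.

We use Azuma's inequality in the following form. If the increments of a martingale have predictable bounds whose squares sum to at most $B$, then its total change $\xi$ satisfies $\E e^{s\xi}\leq e^{s^2B/2}$. For a submartingale, the same holds when $s\leq0$. The increments in $(i)$ are $O(\|\be|_R\|)$, so $(i)$ follows.

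For $(ii)$, we claim that each $v\in R$ keeps at least a quarter of $m_v(\theta)$ with probability at least a constant $c>0$. If $v\notin T_0$, consider the choice $T=T_0$. Either $v$ is unchanged, or it becomes a rim vertex whose parent takes each colour with probability at least $1/4$. If $v\in T_0$, consider the choice $T=T_1$ with $v$ hidden. When $v$ is a rim vertex, all its other neighbours can take the colour of its parent, and then its list survives. When $v$ is deep, it has at most one rim neighbour, so there are two colours either of which can be taken by all its neighbours. Thus, either of two different pairs can survive in its list, and by the triangle inequality one of them keeps a quarter of $m_v(\theta)$. Each of these colourings of a star extends to the forest $G[T_1]$, which proves the claim.

Let $n_v$ count the steps so far with $v\in R$. By the claim, $\Psi=\sum_v(4/c)^{n_v}m_v(\theta)$ is a submartingale. It starts at $m_\bz(\theta)$ and ends at $O(m_{\bz^1}(\theta))$. Each $m_v(\theta)$ is nonincreasing and at most $1$, so the squared bounds on the increments sum to $O(m_\bz(\theta))$. Azuma's inequality shows that $\Psi$ ends below $m_\bz(\theta)/2$ with probability $\exp(-\Omega(m_\bz(\theta)))$.

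For $(iii)$, request a set $U$ of size at most $\sqrt n$, and then colour the loose vertices independently according to their blocks. This gives a proper colouring of $G[U]$ with mean $\bz|_U$.
\end{proof}

\section{Anchors}\label{sec:anchors}

For a position $\by$, let $E=E(\by)$ be the space of vectors whose block at $v$ is zero if $v$ is settled, and is supported on $L(v)$ with sum zero otherwise. Let $M=P_E(\Z^{3n})$. This lattice consists of the $\lambda\in E$ whose entries within each list differ by integers. It is a direct sum of its blocks, its nonzero vectors have norm at least $1/\sqrt2$, and its inner products lie in $\frac16\Z$. Rounding at most two differences in each block gives
\begin{equation}\label{eq:mass}
\dist(\theta,M)^2\leq4m_\by(\theta)\qquad(\theta\in E).
\end{equation}
For a subgroup $\Gamma\subseteq M$ of rank $k$, put $\disc\Gamma=6^k\covol(\Gamma)^2$, which is a positive integer.

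Let $V\subseteq E$ be spanned by vectors of $M$, and let $\Gamma=V\cap M$. The \emph{height} of $V$ is
\[
\Phi(V)=\log\disc\Gamma-\dim V\cdot\log(1/\eta).
\]
We call $V$ \emph{regular} if, for all $\theta\in V$,
\begin{enumerate}
\item[(R1)] $\|\theta_v\|\leq\eta\|\theta\|$ for each vertex $v$;
\item[(R2)] $\dist(\theta,M)\geq\min\{\Lambda,\dist(\theta,\Gamma)\}$.
\end{enumerate}

When vertices are settled and lists shrink, $E$ is replaced by a subspace $E'$. The projection $\pi=P_{E'}$ maps $M$ into the new lattice. As $\pi$ is a contraction,
\begin{equation}\label{eq:disc}
\disc(\pi\Gamma)\leq\disc\Gamma/\disc(\Gamma\cap\ker\pi)\leq\disc\Gamma.
\end{equation}

\begin{lem}\label{lem:height}
Suppose that $V$ satisfies \emph{(R1)}. Let $\mu\in M$, let $\pi$ be as above, and put $V'=\pi(V+\R\mu)$.
\begin{enumerate}
\item[$(i)$] $\dim V\cdot\log(1/\eta)\leq\Phi(V)$ and $\log\disc\Gamma\leq2\Phi(V)$.
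\item[$(ii)$] $\Phi(V')\leq\Phi(V)+\log\max\{1,\|\mu\|^2\}$.
\item[$(iii)$] If $\theta\in V$ violates \emph{(R2)} and $\mu$ is a nearest point of $M$ to $\theta$, then $\Phi(V')\leq\Phi(V)-\log4$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Gamma_0\subseteq\Gamma$ have rank $k$. Choose $k$ vectors of $E$, each the difference of two standard unit vectors in one block, whose projections onto the span of $\Gamma_0$ are independent. By (R1), these projections have norm at most $\sqrt2\eta$. Their inner products with a basis of $\Gamma_0$ form a nonsingular integer matrix. Hadamard's inequality gives $1\leq\covol(\Gamma_0)(\sqrt2\eta)^k$, so $\disc\Gamma_0\geq\eta^{-2k}$. Taking $\Gamma_0=\Gamma$ proves $(i)$.

Now take $\Gamma_0=\Gamma\cap\ker\pi$. Then $\dim\pi V=\dim V-k$, and~\eqref{eq:disc} gives
\[
\Phi(\pi V)\leq\Phi(V)-k\log(1/\eta).
\]
If $\pi\mu\notin\pi V$, adjoining $\pi\mu$ to $\pi\Gamma$ raises the rank by one and multiplies the discriminant by at most $6\dist(\mu,V)^2$. In this case,
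\[
\Phi(V')\leq\Phi(V)+\log\big(6\eta\dist(\mu,V)^2\big).
\]
This proves $(ii)$. It also proves $(iii)$ when $\pi\mu\notin\pi V$, as $\|\theta-\mu\|<\Lambda$ and $6\eta\Lambda^2\leq1/4$.

It remains to prove $(iii)$ when $V'=\pi V$, and we may assume that $k=0$. If $\pi\mu\notin\pi\Gamma$, then $\pi\Gamma$ has index at least two in the lattice of $V'$, and we are done. Otherwise, $\pi\mu=\pi\lambda$ for some $\lambda\in\Gamma$, so $\|\pi(\theta-\lambda)\|<\Lambda$. On the other hand, $\|\theta-\lambda\|>2\Lambda$. If not, every block of $\theta-\lambda$ would have norm at most $2\eta\Lambda=o(1)$, so $\lambda$ would be a nearest point of $M$ to $\theta$, and $\theta$ would satisfy (R2). Thus, $\pi$ halves the length of a vector of $V$, and so divides the discriminant by at least $4$.
\end{proof}

\begin{defn}\label{def:state}
A \emph{state} $\sigma$ of \emph{age} $t\leq N^{1.05}$ consists of a firm position $\by$ (the \emph{centre}) with a $2$-closed core $X$, and a regular subspace $V\subseteq E(\by)$, such that:
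\begin{itemize}
\item some assignment $\bx^\circ$ from the lists satisfies $\bx^\circ-\by\perp V$;
\item the bias is $2tN^{-2}$, $\ \omega_2(X)\leq\beta\delta n/5+tN^{42}$, and $\Phi(V)\leq3t\log n$.
\end{itemize}
Put $W(\sigma)=E(\by)\cap V^\perp$ and $K(\sigma)=\PP\cap(\by+W(\sigma))$. For a closed halfspace $H$, let $\dist_\sigma(H)$ be the distance from $\by$ to $H\cap K(\sigma)$, which is infinite if that set is empty.
\end{defn}

By Lemma~\ref{lem:height}, every state has $\dim V\leq D$ and $\covol\Gamma\leq e^D$. A state of age $0$ exists. Let $X=Z$ be the $2$-closure of the bad vertices. By~\eqref{eq:sparse}, every subgraph of $G[X]$ has a vertex of degree at most two, so we can colour $G[X]$ properly. Make the other blocks uniform on their lists, and take $V=\{0\}$.

\begin{defn}\label{def:pert}
A \emph{perturbation} of $\sigma$ of \emph{order} $i\leq6$ is a firm position $\bz\in\by+W(\sigma)$ whose frame $(X',Z')$ contains the frame $(X,Z)$ of $\by$, such that $X'$ is $(i+2)$-closed and $|X'\setminus X|,|Z'\setminus Z|,\|\bz-\by\|^2\leq N^{11}$. We put $W(\bz)=E(\bz)\cap V^\perp$.
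\end{defn}

The centre is a perturbation of order $0$, and every perturbation lies in $K(\sigma)$ by Proposition~\ref{prop:run}$(iii)$. The next lemma restores the anchors after a move.

\begin{lem}\label{lem:comp}
Let $V$ be the subspace of a state. Let $\pi$ be an orthogonal projection that acts on each block separately and satisfies $\|\pi\theta\|\geq\gamma\|\theta\|$ on $V$, with $\gamma>0$. There is a linear map $f:\R^{3n}\to\pi V$ such that, for all $\bu$ and $v$,
\[
\bu-f(\bu)\perp V,\qquad\|f(\bu)\|\leq\gamma^{-2}\|P_V\bu\|,\qquad\|f(\bu)_v\|\leq\eta\gamma^{-2}\|P_V\bu\|.
\]
If $\pi$ fixes all but $O(N^{11})$ blocks of $E(\by)$, one can take $\gamma^2=1/2$.
\end{lem}
\begin{proof}
The map $P_V\pi$ is symmetric on $V$, with eigenvalues at least $\gamma^2$. Let $\theta\in V$ solve $P_V\pi\theta=P_V\bu$, and set $f(\bu)=\pi\theta$. The last two claims follow from (R1).
\end{proof}

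\section{Margins}\label{sec:margins}

Fix a state $\sigma$, and put $\epsilon=\alpha_0/20$. We use two operations on perturbations: rounding, and a shift inside Proposition~\ref{prop:margin}. Each adds $O(N^{10})$ vertices to the frame, moves the point by $O(N^5)$, and raises the bias by at most $2\epsilon$. We never apply more than nine of them to a centre, whose bias is $o(1)$. So the numerical conditions on perturbations hold throughout, and we do not check them again.

\begin{lem}[Rounding]\label{lem:round}
Let $\bz$ be a perturbation of order $i\leq5$, let $\bp\in\PP\cap(\bz+W(\bz))$, and let $\ell$ be a linear form. Let $J$ be a set of $O(N^{10})$ unsettled vertices containing every $v$ with $\|p_v-z_v\|_\infty>\epsilon$. There is a perturbation $\bz'\in\bz+W(\bz)$ of order $i+1$, in which $J$ is settled, with $\|\bz'-\bp\|=O(\sqrt{|J|})$ and $\ell(\bz')\leq\ell(\bp)$.
\end{lem}
\begin{proof}
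Let $(X,Z)$ be the frame of $\bz$, let $X'=\cl_{i+3}(X\cup\overline J)$, and put $T=(X')^+$. By~\eqref{eq:closure}, $|T|=O(|J|)\leq\sqrt n$. The pair $(X',Z\cup T)$ is a frame. Its new rim vertices and their parents were deep and lie outside $J$, so Lemma~\ref{lem:coupling} applies to their blocks in $\bp$. As $\bp\in\PP$, there is a distribution on proper colourings of $G[T]$ with mean $\bp|_T$; it respects the lists of $\bz$.

Use it to settle $T$ in $\bp$. The outcome $\bp'$ has expectation $\bp$ and differs from $\bp$ only on $\overline T\setminus Z$. Take $f$ from Lemma~\ref{lem:comp} for the projection onto the blocks of $E(\bz)$ outside $\overline T$, and put $\bz'=\bp'-f(\bp'-\bp)$. The correction has norm $O(\sqrt{|J|})$, and its blocks have norm $o(1)$. Since $f$ is linear, $\E\bz'=\bp$. Hence, some outcome has $\ell(\bz')\leq\ell(\bp)$.
\end{proof}

\begin{prop}\label{prop:margin}
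There is a constant $Q\geq1$ with the following property. Let $\bz$ be a perturbation of order $i\leq4$, let $1\leq r\leq N^5$, and let $\bp\in\PP\cap(\bz+W(\bz))$ satisfy $\|\bp-\bz\|\leq r$. For each linear form $\ell$, there is a perturbation $\bz'\in\bz+W(\bz)$ of order $i+2$ such that $\|\bz'-\bz\|\leq Qr$, $W(\bz')\subseteq W(\bz)$, and
\[
\ell(\bz'+\bw)\leq\ell(\bp)\qquad\text{for all }\bw\in W(\bz')\text{ with }\|\bw\|\leq r.
\]
\end{prop}
\begin{proof}
At most $r^2/\epsilon^2$ vertices have $\|p_v-z_v\|_\infty>\epsilon$. Rounding them gives $\bz_1$ with $\ell(\bz_1)\leq\ell(\bp)$. Let $\psi\in W(\bz_1)$ represent $\ell$ on $W(\bz_1)$. Let $J$ consist of the $k=\lceil r^2/\epsilon^2\rceil$ unsettled vertices with the largest $\|\psi_v\|$, or of all of them if there are fewer. Let $\psi'$ be $\psi$ with its blocks in $J$ set to zero.

We claim that some $\bu\in E(\bz_1)$ satisfies
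\[
\|\bu\|\leq2r,\qquad\max_v\|u_v\|\leq\epsilon,\qquad\langle\psi,\bu\rangle\geq r\|\psi'\|.
\]
If $\psi'=0$, take $\bu=0$. Otherwise, let $b=\min_{v\in J}\|\psi_v\|>0$. If $rb\leq\epsilon\|\psi'\|$, take $\bu=r\psi'/\|\psi'\|$. If not, take $u_v=\epsilon\psi_v/\|\psi_v\|$ on $J$ and zero elsewhere; then $\langle\psi,\bu\rangle\geq\epsilon kb\geq r^2b/\epsilon>r\|\psi'\|$.

Take $f$ from Lemma~\ref{lem:comp} for the projection onto $E(\bz_1)$, and shift to $\bz_2=\bz_1-\bu+f(\bu)$. This is a perturbation with the same frame as $\bz_1$. As $\psi$ lies in $E(\bz_1)$ and is orthogonal to $V$, it is orthogonal to $f(\bu)$. So $\ell(\bz_2)\leq\ell(\bp)-r\|\psi'\|$.

Finally, apply Lemma~\ref{lem:round} to $J$, with $\bz_2$ in the roles of both $\bz$ and $\bp$. We obtain $\bz'$ with $\ell(\bz')\leq\ell(\bz_2)$. Each $\bw\in W(\bz')$ lies in $W(\bz_1)$ and vanishes on $J$, so $\ell(\bw)=\langle\psi',\bw\rangle\leq\|\psi'\|\|\bw\|$. All three moves have length $O(r)$.
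\end{proof}

\section{Sampling}\label{sec:sampling}

We now turn a perturbation into a state. This may colour far more than $N^2$ vertices, but the move has length at most $N$ after averaging over any event that is not too rare.

\begin{thm}\label{thm:sample}
Let $\bz$ be a perturbation of a state $\sigma$ of age $t\leq N^{1.05}-1$, and let $\ba\in\Z^{3n}$ with $\|\ba\|\leq2n$. There is a finitely supported random pair $(\sigma',\bx)$, where $\sigma'$ is a state of age $t+1$ with centre $\by'$ and $\bx$ is an assignment, such that:
\begin{enumerate}
\item[$(i)$] always, $\bx,\by'\in\bz+W(\bz)$ and $W(\sigma')\subseteq W(\bz)\cap\ba^\perp$;
\item[$(ii)$] for each event $\mathcal E$ of probability at least $e^{-N}$, both $\E[\by'\mid\mathcal E]$ and $\E[\bx\mid\mathcal E]$ are within distance $N$ of $\bz$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\by$, $V$ and $\Gamma$ belong to $\sigma$. We proceed in four stages.

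\emph{Restoring regularity.}
Let $B$ be the set of vertices with $\|z_v-y_v\|_\infty>N^{-2}$. It contains every vertex whose list has changed, and $|B|\leq N^{15}$. Start a run from $\bz$ by requesting $\overline B$. Let $U$ be the projection of $V+\R\ba$ onto the current space $E$. While $U$ is not regular, do the following.
\begin{itemize}
\item If (R1) fails at a vertex $v$, request $v$ and project $U$ onto the new space $E$.
\item Otherwise, choose $\theta$ violating (R2), and adjoin to $U$ a nearest point of $M$ to $\theta$.
\end{itemize}
Consider the times at which (R1) holds. By Lemma~\ref{lem:height}, the height is at most $\Phi(V)+3\log n$ at the first of them, drops by at least $\log4$ from each to the next, and stays nonnegative. So there are $O(D)$ such times. Each stretch of consecutive requests begins with dimension $O(D)$ and discriminant $e^{O(D)}$. By~\eqref{eq:disc}, a request never raises the discriminant. If it preserves the dimension, it multiplies the discriminant by at most $1-\eta^2$, because the block at $v$ is deleted. Thus, there are $O(D^2/\eta^2)\leq N^{41}$ requests in all.

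Let $\bz^1$ be the final position and $V'$ the final subspace. The core is $2$-closed, and by~\eqref{eq:weight} its value of $\omega_2$ exceeds that of $\sigma$ by at most $N^{42}$. Every unsettled vertex lies outside $B$, and so does the parent of every rim vertex that was deep in $\sigma$. Hence, $\bz^1$ has bias $(2t+1)N^{-2}$.

\emph{Enough freedom survives.}
Let $\theta\in V$ satisfy $\dist(\theta,\Gamma)\geq\Lambda$. By (R2) and~\eqref{eq:mass}, $m_\by(\theta)\geq\Lambda^2/4$. Only $O(N^{11})$ lists differ in $\bz$, so $m_\bz(\theta)\geq\Lambda^2/5$. The function $\sqrt{m_{\bz^1}}$ on $V$ is $\Gamma$-periodic and $\sqrt2$-Lipschitz. Comparing volumes, the set of such $\theta$ has a $\frac14$-net modulo $\Gamma$ of size $\exp(O(D\log n))$. Proposition~\ref{prop:run}$(ii)$ and a union bound show that, with probability $1-o(1)$,
\begin{equation}\label{eq:survive}
m_{\bz^1}(\theta)=\Omega(\Lambda^2)\qquad\text{for all }\theta\in V\text{ with }\dist(\theta,\Gamma)\geq\Lambda.
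\end{equation}
By Proposition~\ref{prop:run}$(i)$, $\E\|P_V(\bz^1-\bz)\|^2=O(D)$. Call the run \emph{good} if~\eqref{eq:survive} holds and $\|P_V(\bz^1-\bz)\|=O(\sqrt D)$. With suitable constants, this has probability at least $1/2$.

Fix a good run. Let $\widehat E$ be defined like $E(\bz^1)$, but including the lists of the loose vertices. If $\theta\in V$ has norm $\Lambda$, then $\dist(\theta,\Gamma)=\Lambda$ by (R1), and $m_{\bz^1}(\theta)\leq2\|P_{\widehat E}\theta\|^2$. So Lemma~\ref{lem:comp} applies to $P_{\widehat E}$ with $\gamma=\Omega(1)$. Put $\bz^2=\bz^1-f(\bz^1-\bz)$. Then
\[
\bz^2-\bz\perp V,\qquad\|\bz^2-\bz^1\|=O(\sqrt D),\qquad\|\bz^2-\bz^1\|_\infty=O(\eta\sqrt D).
\]
The blocks of $\bz^2$ are probability vectors with the same supports as those of $\bz^1$, and their nonzero entries are $\Omega(1)$.

\emph{Meeting the anchors exactly.}
Draw an assignment $\bx$ with independent blocks and mean $\bz^2$. For $\lambda\in\Gamma$, we have $\langle\lambda,\bx-\bz^2\rangle=\langle\lambda,\bx-\bx^\circ\rangle\in\Z$. Let $F$ be the Voronoi cell of $\Gamma$ in $V$, and put $\varphi(\theta)=\E\exp(2\pi\mathrm i\langle\theta,\bx-\bz^2\rangle)$. Orthogonality of characters gives
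\[
\Pr[\bx-\bz^2\perp V]=\frac1{\covol\Gamma}\int_F\varphi(\theta)\,d\theta.
\]
The function $\varphi$ is a product over the vertices. The factor at $v$ has modulus at most $\exp(-\Omega(m_v(\theta)))$. By~\eqref{eq:survive}, $|\varphi(\theta)|\leq\exp(-\Omega(\Lambda^2))$ for $\theta\in F$ with $\|\theta\|\geq\Lambda$.

Suppose that $\|\theta\|\leq\Lambda$. Then $\|\theta_v\|\leq\eta\Lambda=o(1)$, and $\langle\theta_v,x_v-z^2_v\rangle$ has mean zero. So the factor at $v$ has argument $O(\|\theta_v\|^3)$. The arguments sum to $O(\eta\Lambda^3)=o(1)$, and hence $\operatorname{Re}\varphi(\theta)\geq0$. On the ball $\|\theta\|\leq1/10$, which lies in $F$, we have $|\varphi(\theta)-1|\leq\pi^2\|\theta\|^2<1/2$. Since $\dim V\leq D$ and $\covol\Gamma\leq e^D$, it follows that
\begin{equation}\label{eq:llt}
\Pr[\bx-\bz^2\perp V]\geq\exp(-O(D\log n)).
\end{equation}
(If $V=\{0\}$, this is trivial.)

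\emph{The new state.}
Let $\Pi$ be the orthogonal projection onto the sum of $V'$ and the loose blocks of $\widehat E$. Put $\by'=\bz^2+\Pi(\bx-\bz^2)$. The experiment \emph{succeeds} if the run is good, $\bx-\bz^2\perp V$, and $\|P_{V'}(\bx-\bz^2)\|\leq N$. Given a good run, Hoeffding's inequality and a net on the unit sphere of $V'$ show that the last condition fails with probability at most $\exp(O(D)-\Omega(N^2))$. By~\eqref{eq:llt}, success has probability at least $\exp(-N^{1.2})$. We condition on it.

The point $\by'$ agrees with $\bx$ on the settled vertices. On the others, it differs from $\bz^1$ by $O(\eta N)\leq N^{-2}$ per block, by (R1) for $V'$. So it is a firm position of bias $2(t+1)N^{-2}$, and $\bx-\by'\in E(\by')\cap V'^\perp$. Thus, $\by'$ and $V'$ form a state $\sigma'$ of age $t+1$, with $\bx$ in the role of $\bx^\circ$. The space $V'$ contains the projection of $V+\R\ba$ onto $E(\by')$, so $W(\sigma')\subseteq W(\bz)\cap\ba^\perp$. Also $\bx-\bz\in W(\bz)$. This proves $(i)$.

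For $(ii)$, return to the unconditioned experiment. Let $\xi=(\bz^1-\bz)+\Pi(\bx-\bz^2)$, where the second term is omitted if the run is not good. For a fixed unit vector $\be$, Hoeffding's lemma given the run and Proposition~\ref{prop:run}$(i)$ yield $\E e^{s\langle\be,\xi\rangle}\leq e^{O(s^2)}$. By Jensen's inequality, any event $\mathcal F$ of probability $q$ therefore satisfies $\|\E[\xi\mid\mathcal F]\|=O(\sqrt{\log(1/q)})$. Take $\mathcal F$ to be success together with $\mathcal E$, so that $q\geq\exp(-N^{1.2}-N)$. Since $\by'-\bz=\xi+(\bz^2-\bz^1)$ on success,
\[
\|\E[\by'-\bz\mid\mathcal F]\|=O(N^{0.6}+\sqrt D)\leq N.
\]
The bound for $\bx$ is obtained by replacing $\Pi$ with the identity.
\end{proof}

\begin{cor}\label{cor:step}
Let $\sigma,\bz,\ba$ be as in Theorem~\ref{thm:sample}, and let $\mathcal H$ be a family of fewer than $e^N$ closed halfspaces. There is a state $\sigma'$ of age $t+1$ with the following property. For each $H\in\mathcal H$ with $\dist_{\sigma'}(H)<\infty$, there are $\bp\in H\cap\PP\cap(\bz+W(\bz))$ and $\bw\perp\ba$ such that
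\[
\|\bw\|\leq\dist_{\sigma'}(H),\qquad\|\bp-\bz-\bw\|\leq N.
\]
\end{cor}
\begin{proof}
For $H\in\mathcal H$, let $s_H\in[0,\infty]$ be least such that the event $\mathcal E_H=\{\dist_{\sigma'}(H)\leq s_H\}$ has probability at least $e^{-N}$. By a union bound, some outcome has $\dist_{\sigma'}(H)\geq s_H$ for all $H$. We choose this outcome.

If $s_H<\infty$, then for each outcome in $\mathcal E_H$ let $\bq$ be the point of $H\cap K(\sigma')$ nearest to its centre $\by'$. Put $\bp=\E[\bq\mid\mathcal E_H]$ and $\bw=\E[\bq-\by'\mid\mathcal E_H]$. Convexity and Theorem~\ref{thm:sample} give all the required properties.
\end{proof}

\begin{cor}\label{cor:cover}
Let $\sigma$ be a state of age at most $N^{1.05}-1$. If three closed halfspaces $H_1,H_2,H_3$ cover the assignments, then $\dist_\sigma(H_i)\leq N^2$ for some $i$.
\end{cor}
\begin{proof}
Suppose not, and write $H_i=\{\ell_i\geq b_i\}$. Put $r_i=N^{3/2}(4Q)^{1-i}$, and let $\bz_0$ be the centre. For $i=1,2,3$, apply Proposition~\ref{prop:margin} with $\bz=\bp=\bz_{i-1}$, radius $r_i$ and form $\ell_i$ to obtain $\bz_i$. The point $\bz_{i-1}$ lies in $K(\sigma)$ within distance $N^2$ of the centre, so it is not in $H_i$. Hence, $H_i$ contains no point of $\bz_i+W(\bz_i)$ within distance $r_i$ of $\bz_i$. Also, $\|\bz_3-\bz_i\|\leq r_i/2$.

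Apply Theorem~\ref{thm:sample} to $\bz_3$ with $\ba=0$. Some $H_i$ contains $\bx$ with probability at least $1/3$. The mean of $\bx$ on this event lies in $H_i\cap(\bz_i+W(\bz_i))$, within distance $N+r_i/2\leq r_i$ of $\bz_i$. This is a contradiction.
\end{proof}

\section{Putting the pieces together}\label{sec:final}

\begin{thm*}[Theorem~\ref{thm:sparse} restated]
Let $G$ be $(\Delta,\delta)$-sparse, with $n$ large. Every semantic cutting planes refutation whose axioms are valid on $\PP$ has $n^{\Omega(\log n)}$ lines.
\end{thm*}
\begin{proof}
Put $k=\lfloor\log N/\log(12Q)\rfloor$, and suppose that there is a refutation with $S<N^k$ lines. For $0\leq j\leq k$, let
\[
r_j=N^5(12Q)^{-j}\geq N^4,\qquad S_j=S/N^j.
\]
We always apply Corollary~\ref{cor:step} to the family of the $2S<e^N$ halfspaces $H_h^\pm$.

We construct states $\sigma_j$ of age at most $jN^{1.01}$, and initial segments $I_j$ of the refutation, such that:
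\begin{enumerate}
\item[(A)] at most $S_j$ lines $g\in I_j$ satisfy $\dist_{\sigma_j}(H_g^-)\leq3Qr_j$;
\item[(B)] if $j>0$, then $I_j$ consists of the lines preceding some line $h_j$ that is not an axiom and satisfies $\dist_{\sigma_j}(H^+_{h_j})\geq r_j$.
\end{enumerate}
Let $\sigma_0$ be a state of age $0$, and let $I_0$ be the whole refutation.

Given $\sigma_j$, write $r=r_j$. We shall update a current state $\sigma$, initially $\sigma_j$, fewer than $N^{1.01}$ times. Each update applies Corollary~\ref{cor:step} to the centre of $\sigma$, and so lowers each distance by at most $N$. The total loss is less than $N^3$.

At all times, some line $g\in I_j$ has $\dist_\sigma(H_g^-)\leq r$. For $j=0$, take the last line. For $j>0$, (B) gives $\dist_\sigma(H^+_{h_j})\geq r-N^3>N^2$, so Corollary~\ref{cor:cover} supplies a premise of $h_j$. For $j=k$, this contradicts (A), as $S_k<1$. It therefore suffices to construct $\sigma_{j+1}$ when $j<k$.

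Let $\by$ be the centre of $\sigma$, and let $h$ be the first line with $\dist_\sigma(H_h^-)\leq r$. It lies in $I_j$ and is not an axiom. Proposition~\ref{prop:margin} gives a perturbation $\bz$ with $\|\bz-\by\|\leq Qr$ such that $H_h^-$ contains every point of $\bz+W(\bz)$ within distance $r$ of $\bz$. Let $\mathcal C$ be the set of lines $g$ preceding $h$ for which $H_g^-\cap K(\sigma)$ has a point within distance $r/2$ of $\bz$. By the choice of $h$,
\begin{equation}\label{eq:cap}
r<\dist_\sigma(H_g^-)\leq2Qr\qquad(g\in\mathcal C).
\end{equation}
In particular, every line of $\mathcal C$ is among those counted in (A).

\emph{Case 1: $|\mathcal C|\leq S_{j+1}$.}
Apply Corollary~\ref{cor:step} to $\bz$ with $\ba=0$. Call the result $\sigma_{j+1}$, and put $h_{j+1}=h$. Suppose that $g$ precedes $h$ and $\dist_{\sigma_{j+1}}(H_g^-)\leq3Qr_{j+1}=r/4$. Then $H_g^-\cap K(\sigma)$ has a point within distance $r/4+N\leq r/2$ of $\bz$, so $g\in\mathcal C$. This proves (A). Moreover, $H_h^+$ is disjoint from $H_h^-$, so $\dist_{\sigma_{j+1}}(H_h^+)\geq r-N\geq r_{j+1}$. This proves (B).

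\emph{Case 2: $|\mathcal C|>S_{j+1}$.}
For $g\in\mathcal C$, let $\bp_g$ be the point of the convex set $H_g^-\cap K(\sigma)$ nearest to $\by$, and let $\rho=\|\bp_g-\by\|$. Every point $\bq$ of that set satisfies
\begin{equation}\label{eq:convex}
\langle\bq-\by,\bp_g-\by\rangle\geq\rho^2,\qquad\|\bq-\by\|^2\geq\rho^2+\|\bq-\bp_g\|^2.
\end{equation}
Taking $\bq$ within distance $r/2$ of $\bz$ gives $\langle\bz-\by,\bp_g-\by\rangle\geq\rho^2-\rho r/2\geq r^2/2$. Thus, $\bz\neq\by$, and the unit vector $\be$ in the direction of $\bz-\by$ satisfies
\[
\langle\be,\bp_g-\by\rangle\geq r/(2Q)\qquad(g\in\mathcal C).
\]
Let $\ba$ be a nearest integer vector to $n\be$, so that $\|\ba-n\be\|\leq\sqrt n$. Apply Corollary~\ref{cor:step} to $\by$ and $\ba$, obtaining $\sigma'$. We claim that
\begin{equation}\label{eq:push}
\dist_{\sigma'}(H_g^-)\geq\dist_\sigma(H_g^-)+\frac r{50Q^3}\qquad(g\in\mathcal C).
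\end{equation}
By~\eqref{eq:cap}, we may assume that the left-hand side is at most $3Qr$. Take $\bp$ and $\bw$ from the corollary. Since $\bw\perp\ba$, we have $|\langle\be,\bw\rangle|\leq\|\bw\|/\sqrt n\leq1$. So $\langle\be,\bp-\by\rangle\leq N+1$, and hence $\|\bp-\bp_g\|\geq r/(3Q)$. Using~\eqref{eq:convex} and $\rho\leq2Qr$, we find
\[
\dist_{\sigma'}(H_g^-)\geq\|\bp-\by\|-N\geq\sqrt{\rho^2+\frac{r^2}{9Q^2}}-N\geq\rho+\frac r{45Q^3}-N.
\]
As $r\geq N^4$, this proves~\eqref{eq:push}. We update $\sigma$ to $\sigma'$, choose $h$, $\bz$ and $\mathcal C$ afresh, and repeat.

By~\eqref{eq:cap},~\eqref{eq:push} and the bound $N^3$ on the total loss, a given line belongs to $\mathcal C$ in at most $200Q^4$ occurrences of Case~2. Each occurrence involves more than $S_j/N$ of the at most $S_j$ lines counted in (A). So Case~2 occurs at most $200Q^4N<N^{1.01}-1$ times before Case~1 produces $\sigma_{j+1}$. All ages remain below $(k+1)N^{1.01}\leq N^{1.05}-1$, as required.

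We conclude that $S\geq N^k=n^{\Omega(\log n)}$.
\end{proof}

\end{document}
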